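\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\th{\theta}
\newcommand{\Lam}{\Lambda}
\newcommand{\lam}{\lambda}
\newcommand{\sig}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbb G}
\newcommand{\Hk}{\mathcal H}
\newcommand{\Wk}{\mathcal W}
\newcommand{\Fk}{\mathcal F}
\newcommand{\Gk}{\mathcal G}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ls}{\lesssim}

\begin{document}

\title[Exact gauge for radial projections]{The exact Hausdorff gauge for radial projections of self-similar sets of dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
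We show that the radial projection of a purely unrectifiable planar self-similar 1-set with the Open Set Condition, taken from an arbitrary point, has positive and $\sigma$-finite Hausdorff measure in the gauge $r\log(1/r)\log\log\log(1/r)$.
\end{abstract}

\maketitle

\section{Introduction}

Given $a\in\R^2$, write $P_a(x)=(x-a)/|x-a|$ for $x\ne a$. Simon and Solomyak \cite{SS} proved that $P_a$ maps the four corner Cantor set onto a set of length zero, whatever the point $a$, and that the same is true of every set in the theorem below. We find the exact size of these projections. Let $\Hk^h$ be the Hausdorff measure for the gauge
$$
h(r)=r\,\log\frac1r\,\log\log\log\frac1r .
$$

\begin{theorem}\label{main}
Suppose that $\Lam\subset\R^2$ is a self-similar 1-set which satisfies the Open Set Condition and is not contained in a line. Then for every $a\in\R^2$ the set $P_a(\Lam\setminus\{a\})$ has positive and $\sigma$-finite $\Hk^h$ measure. The measure is finite if $a\notin\Lam$ and the orthogonal parts of the similitudes generate an infinite group.
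\end{theorem}

Here $\Lam=\bigcup_{i=1}^mS_i(\Lam)$ is compact and $S_i(x)=\lam_iO_ix+b_i$, with $0<\lam_i<1$ and $O_i$ orthogonal. The Open Set Condition asks for a nonempty open set containing its images under the $S_i$ as disjoint subsets. Under this condition, $\Lam$ is a 1-set, that is, $0<\Hk^1(\Lam)<\infty$, exactly when $\sum\lam_i=1$. The sets in the theorem are purely unrectifiable \cite{Hu,Ma}.

Thus the projection is null for every gauge that is $o(h)$, for instance $r\log(1/r)$; the gauge $r$ gives the theorem of \cite{SS}. By the positivity statement, this range of gauges cannot be extended to include $h$ for any $\Lam$ or any $a$.

Bond, \L aba and Zahl \cite{BLZ} made \cite{SS} quantitative for homotheties of equal ratios. Combined with the Favard length estimate of Marshall and Uriarte-Tuero \cite{MU}, their result bounds the length of the radial projection of the $\delta$-neighborhood of the four corner set by $(\log\log(1/\delta))^{-1/2+o(1)}$. This yields gauges of size $r(\log\log(1/r))^{1/2-\eps}$. In the other direction, an argument of Hochman included in \cite{BLZ} shows that radial projections of strongly separated homothetic 1-sets have dimension one. Stronger upper bounds are known on average over a family of nonlinear projections \cite{LMT,MU}, and for all orthogonal projections of specially constructed sets \cite{JMMR}.

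From \cite{SS} we take the plan of finding stacks of cylinders along the line of sight near a typical point. The height of a stack behaves like a critical branching process, as it does for random Cantor sets \cite{PS}. The factor $h(r)/r$ is familiar from planar Brownian motion \cite{Ta} and super-Brownian motion \cite{LP}. Since our sets are deterministic, the main work is to find a substitute for independence. For this we use a flattening theorem of Khalil \cite{Kh} and a projection theorem of Orponen--Shmerkin \cite{OS} and Ren--Wang \cite{RW}.

\section{Preliminaries}

We normalize so that $0\in\Lam$ and $\operatorname{diam}\Lam\le1$. Constants $c,C>0$, and those implied by $\ls$ and $\asymp$, may depend on the maps $S_i$ and change from line to line. We write $E^{(r)}$ for the $r$-neighborhood of $E$ and $|E|$ for its length. ``Dyadic'' means a power of two.

For a finite word $w$, possibly empty, write $S_wx=A_wx+b_w$ with $A_w=\lam_wO_w$, and $\Lam_w=S_w\Lam$. We call $A_w$ the {\em type} and $d(w)=-\log_2\lam_w$ the {\em depth} of $w$. As planar rotations commute, words of depth at most $t\ge2$ have at most $t^C$ types. Let $\G$ be the group generated by the $O_i$.

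Let $\mu=(\lam_1,\dots,\lam_m)^{\mathbb N}$ be the product measure on $\Sigma=\{1,\dots,m\}^{\mathbb N}$, let $\mu_w$ be its restriction to the cylinder $[w]$, and let $\nu$ be its image on $\Lam$. We use the same letter for a sequence and the point it codes. The shortest prefix of $x$ of depth at least $t$ is $x|t$, and $\Wk(t)$ is the set of all such prefixes. We write $u\preceq v$ if $u$ is a prefix of $v$, and $x\wedge y$ for the longest common prefix.

For $x\in\Lam$, $r\le1$ and every line $\ell$ we have
\begin{gather}
\nu(B(x,r))\asymp r,\qquad \nu(\ell^{(r)})\ls r^c,\label{reg}\\
\mu\Big\{x:\ x\in\bigcup_{i\ne x_1}\Lam_i^{(r)}\Big\}\ls r^c,\qquad
\iint_{x_1\ne y_1,\ |x-y|\le r}\frac{d\mu\,d\mu}{|x-y|}\ls r^c.\label{bdry}
\end{gather}
The first estimate is in \cite{Hu}. For the second, iterate the fact that every line is at distance at least $c$ from some cylinder of a fixed generation. For the third, the open set can be chosen to contain a cylinder $\Lam_z$, by \cite{Sch}. Then $z$ cannot occur in the sequences in question between the second place and depth $\log_2(1/r)-C$. The fourth estimate follows from the first and the third.

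By \eqref{reg} and self-similarity, $\nu(B(x,r)\cap\ell^{(\eps r)})\ls\eps^c\nu(B(x,r))$. For measures with this property, Khalil \cite{Kh} proved that for each $\eps>0$ there is $\tau>0$ with
$\operatorname{area}\{|\xi|\le R:|\widehat\nu(\xi)|>R^{-\tau}\}\ls_\eps R^\eps$ for all $R\ge1$.
Since $\int_{|\xi|\le R}|\widehat\nu|^2\ls R$, we get $\int_{|\xi|\le R}|\widehat\nu|^4\ls R^{1-c}$, that is,
\begin{equation}\label{energy}
\nu^4\{(x,x',y,y'):\ |x-x'-y+y'|\le r\}\ls r^{1+c}.
\end{equation}

For $\th\in S^1$ let $p_\th x=\th\cdot x$ and $\th_w=O_w^{-1}\th$. Norms of functions of $\th$ refer to arc length. We need the following case of the discretized projection theorem.

\begin{theorem}[\cite{OS,RW}]\label{proj}
For $0<s<1$ and $0<b<(1+s)/2$ there is $\eps>0$ such that the following holds for small $\delta$. Call $\th$ {\em poor} if some $\delta^{-b}$ intervals of length $\delta$ carry $p_\th\nu$-mass at least $\delta^\eps$. Then the poor directions can be covered by arcs of lengths $r_i\ge\delta$ with $\sum r_i^s\le\delta^\eps$.
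\end{theorem}

The usual statement is that every $(\delta,s,\delta^{-\eps})$-set of directions contains one that is not poor. The form above follows by the discrete Frostman lemma.

For $|a|\ge4$ let $\th_a(x)$ be $P_a(x)$ rotated by $\pi/2$, and let $F_a(x)=|a|\arg(x-a)$ on the unit disc. Then $\nabla F_a=|a|\th_a(x)/|x-a|$ and $|\nabla^2F_a|\ls1/|a|$.

Let $\xi_j$, $j\ge1$, be independent and uniform on $[-2^{-j},2^{-j}]$, and let $\varphi$ be the density of $\sum\xi_j$. It is smooth, even, at most 1, and positive exactly on $(-1,1)$. Put $\varphi_t(s)=2^t\varphi(2^ts)$, $\psi_t=\varphi_t*\varphi_t$, and
$$
V_t(\th)=\iint\psi_t(p_\th(x-y))\,d\mu\,d\mu,\qquad
\sig_t(\th)=\iint_{x_1\ne y_1}\psi_t(p_\th(x-y))\,d\mu\,d\mu .
$$
Sorting pairs by their common prefix gives
\begin{equation}\label{tree}
V_t(\th)=\sum_{d(w)<s}\lam_w\sig_{t-d(w)}(\th_w)+\sum_{v\in\Wk(s)}\lam_vV_{t-d(v)}(\th_v).
\end{equation}
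Let $t\ge1$. Since $V_t(\th)=\|p_\th\nu*\varphi_t\|_{L^2(\R)}^2$, Cauchy--Schwarz shows that $V_t(\th)\asymp2^t\nu^2\{|p_\th(x-y)|\le C2^{-t}\}$ and that $V_s\ls V_t$ for $s\le t+C$. In particular, $V_t$ varies by a bounded factor on arcs of length $2^{-t}$. Also $\|V_t\|_1\ls t$, and $\int\sig_t\,d\th$ has a positive limit as $t\to\infty$. Put
$$
\osc_s(\th)=\sup_{s\le t\le s+1}|\sig_t(\th)-\sig_s(\th)|.
$$
This function is $O(2^s)$ and has Lipschitz constant $O(4^s)$.

Let $\Gk_R$ be the class of 1-Lipschitz functions supported in $[-R,R]$ with integral zero. For $F:\Lam\to\R$ and an integer $t\ge1$ define
$$
\disc_t(F)=\sum_{A,A'}\sup_{G\in\Gk_8}\Big|\sum\lam_u\lam_v2^tG\big(2^t(F(b_u)-F(b_v))\big)\Big|,
$$
where the inner sum is over $u,v\in\Wk(t)$ of types $A,A'$ with $u_1\ne v_1$. It is small when the relative positions of overlapping images of cylinders are equidistributed.

Finally, let $F$ be 2-Lipschitz. Call $x$ {\em $K$-heavy} on the window $[i,i']$ if
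$$
\mu\{y\in[x|i]:\ |F(y)-F(x)|\le4\cdot2^{-i'}\}>K2^{-i'},
$$
and {\em $K$-light} otherwise. Every $x$ is $2^{i'-i}$-light. We use two facts.

\smallskip
(W1) Let $0=i_0<\dots<i_r$ and let $I$ be an interval of length $2^{1-i_r}$. The points of $F^{-1}(I)$ that are $K_l$-light on $[i_{l-1},i_l]$ for all $l$ meet at most $\prod_l(K_l/\lam_{\min})$ cylinders of $\Wk(i_r)$. Indeed, within one cylinder of $\Wk(i_{l-1})$ they meet at most $K_l/\lam_{\min}$ cylinders of $\Wk(i_l)$.

(W2) Let $u\in\Wk(i)$ and $\delta=2^{i-i'}$. Suppose that $F=p_{\th'}$ with $|\th'-\th|\ls\delta$, or that $F=F_a$, $i'\le2i$ and $\th\in\th_a(\Lam_u)$. If $ux$ is $K$-heavy, then $\nu\{y:|p_{\th_u}(y-x)|\le C\delta\}\ge K\delta$. The set of $x$ satisfying this inequality has measure $\ls V_{i'-i}(\th_u)/K$, by Markov's inequality.

\section{Proof of the main theorem}

The set $\Lam\setminus\{a\}$ is a countable union of cylinders $\Lam_w$ with $|S_w^{-1}a|\ge4$, and a finite union if $a\notin\Lam$. So we may assume $|a|\ge4$ and study $\th_a(\Lam)$. In this section constants may depend on $a$. We state three lemmas and a proposition, postpone their proofs, and deduce the theorem.

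\begin{lemma}[Pair Lemma]\label{pair}
We have $\|\disc_t(p_\th)\|_1+\|\osc_t\|_1\ls2^{-ct}$. If $\G$ is finite and
$$
\Theta_i=\{\th:\ \text{for some }O\in\G,\ \sig_t(O\th)\ge1/i\text{ for all }t\ge i\},
$$
then $S^1\setminus\bigcup_i\Theta_i$ is a countable union of sets of Hausdorff dimension less than one.
\end{lemma}

\begin{lemma}\label{apriori}
There is $X_0\subset\Sigma$ with $\mu(X_0)>0$ such that, for dyadic $k\ge2$ and every arc $I$ of length $2^{-k}$, at most $e^{C\log^2k}$ words $u\in\Wk(k)$ satisfy $[u]\cap X_0\ne\emptyset$ and $\th_a(b_u)\in I$.
\end{lemma}

Given $s$, condition on $u=x|k$, where $k\asymp s$ is dyadic and $k\ge s$. There are $k^C$ types of $u$, and the rest of $x$ is independent of $u$. Hence, for all $j\ge0$, $s\ge1$ and $E\subset S^1$,
\begin{equation}\label{transfer}
\mu\{x\in X_0:\ O_{x|j}^{-1}\th_a(x)\in E\}\ls e^{C\log^2s}\,|E^{(2^{-s})}|.
\end{equation}

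\begin{lemma}[Perspective Lemma]\label{persp}
For large $j$ there is $E_j\subset S^1$ with $|E_j^{(2^{-j})}|\le2^{-j^{1/3}}$ and the following property. If $2^j\le|a'|<2^{j+1}$, $\th_{a'}(0)\notin E_j$ and $\frac12\le|\rho|\le2$, then
$$
\disc_t(\rho F_{a'})\le2^{-t^{0.95}}\qquad\text{for }j^{0.9}\le t\le j^{1.02}.
$$
\end{lemma}

The range of $t$ goes far beyond $t=j$, where the linear approximation of $F_{a'}$ breaks down.

Let $A_0=3m+10$. We shall choose a large $B_0$, then $B$ as large as we please, and then a small $\kappa>0$. For a large integer $N$ put
$$
g=\sig_{\lceil B_0\log\log N\rceil},\qquad T=\lceil\log^BN\rceil,\qquad T'=\lfloor T/(2\log_2(1/\lam_{\min}))\rfloor .
$$
The supremum and the Lipschitz constant of $g$ are at most $\log^{CB_0}N$. A set of directions is {\em $N$-small} if it is covered by sets $D_s$, $s\ge1$, with $|D_s^{(2^{-s})}|\ls2^{-s^\kappa}\log^{-A_0}N$. A word $w$ is {\em regular} for a function $F$ if $F_w=\lam_w^{-1}F\circ S_w$ satisfies $\disc_t(F_w)\le2^{-t^{0.95}}$ for $N^{0.95}\le t\le N$.

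\begin{prop}\label{dens}
There is a set of directions, called $N$-typical, whose complement is $N$-small, such that the following holds. Fix $\beta\in(0,1]$ and $C_0\ge1$. Let $N$ be large, let $\th$ be $N$-typical, and let $n\in[\sqrt N,N]$ be dyadic.

{\rm(a)} Suppose that
\begin{equation}\label{var}
\sum_{|w|<T'}\lam_wg(\th_{uw})\ge\beta T\quad\text{for every word }u .
\end{equation}
Let $1\le y\le\frac\beta{600}\log\log N$. Then for $x$ in a set of measure at least $\frac12e^{-300y/\beta}$ there is $j\in[0,n]$ with $p_\th\nu(B(p_\th x,3\cdot2^{-j}))\ge yn2^{-j}$.

{\rm(b)} Suppose that $n\ge N^{0.99}$ and that $|\nabla F-\th|\le2^{-N^{0.98}}$ on the unit disc. Let $X$ be a Borel set of sequences $x$ whose prefixes of depth at most $N$ are regular for $F$, and for which
$$
n/C_0\le\sum_{w\preceq x,\ d(w)<n}g(\th_w)\le C_0n .
$$
Then there is $X'\subset X$ with $\mu(X\setminus X')\ls_{C_0}\log^{-2}N$ such that, for $x,x'\in X'$,
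\begin{gather}
\mu\big(X\cap F^{-1}B(F(x),r)\big)\ls_{C_0}rn\log\log N\quad\text{if }r\ge2^{-n/2},\label{frost}\\
|F(x)-F(x')|>2^{-n}\quad\text{if }d(x\wedge x')<n^{0.9995}.\label{sep}
\end{gather}
\end{prop}

The idea is as follows. Stacks at depth $n$ usually have height about $n$. By (a), the height $cn\log\log n$ occurs often enough for the Vitali argument of \cite{SS} to work with the gauge $h$. By (b), much higher stacks are rare inside one cylinder, and different cylinders soon stop overlapping.

\subsection*{Proof of the upper bound in Theorem \ref{main}}

{\em Step 1: condition \eqref{var}.} If $\G$ is finite, let $\Theta=\Theta_i$ for a fixed $i$. The random walk on $\G$ is irreducible, so \eqref{var} holds on $\Theta$ with $\beta=c/i$ for large $N$.

If $\G$ is infinite, let $\Theta=S^1$. By \cite[Section 4]{SS}, some $O_z$ is a rotation through $2\pi\alpha$ with $\alpha$ irrational. Let $q$ be a large continued fraction denominator of $\alpha$, and choose $N$ with $T\asymp q^4$. Put $Mf(\th)=\sum\lam_if(\th_i)$ and $\bar g=\frac1{T'}\sum_{l<T'}M^lg$. Then
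$$
\sum_i\lam_i\|\bar g\circ O_i^{-1}-\bar g\|_2^2=2\langle\bar g-M\bar g,\bar g\rangle\ls T^{-1}\log^{CB_0}N,
$$
so the same bound holds for $\|\bar g\circ O_z-\bar g\|_2^2$. For frequencies $0<|k|<q$ use $\operatorname{dist}(k\alpha,\mathbb Z)\ge1/(2q)$, and for $|k|\ge q$ use the Lipschitz bound. This bounds the variance of $\bar g$ by $T^{-1/2}\log^{CB_0}N$. For large $B$, the Lipschitz bound now shows that $\bar g$ is uniformly close to its mean. So \eqref{var} holds for all $\th$ and a fixed $\beta$, along a sequence $N\to\infty$.

By Lemma \ref{pair}, in both cases it suffices to prove that $\Hk^h(\th_a(\Lam)\cap\Theta)<\infty$. Constants may now depend on $\beta$.

\smallskip
{\em Step 2: exceptional directions.} Cut a $\mu$-random sequence into shortest nonempty orientation preserving words, which we call pieces. They are i.i.d., and their lengths have exponential tails. Let $w^i$ consist of the first $i$ pieces. The angle of $O_{w^i}$ is a linear function of a vector $\zeta_i\in\mathbb Z^m$ which counts each letter with a sign given by the orientation of the preceding prefix.

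Thus $\zeta_i$ is a random walk. Let $e\le m$ be the dimension of the affine hull of its steps. Then $\sup_z\mu(\zeta_i=z)\ls i^{-e/2}$, see \cite{Es}. Let $\mathcal T_J$ be the set of possible values of $(i,\zeta_i)$ with $i\le J$ and $|\zeta_i-\E\zeta_i|\le\sqrt J\log N$. It has $O(J^{1+e/2}\log^eN)$ elements. We use the values $J=2C_1n$ for dyadic $n\in[\sqrt N,2N]$, where $C_1$ is a large constant. By Bernstein's inequality, outside an event of probability $O(N^{-10})$, for all these $J$ the walk stays in $\mathcal T_J$ until time $J$ and $d(w^J)\ls J$.

Let $\mathcal E_N$ be the set of $\th$ such that, for one of these $J$, the direction $\th_{w^i}$ fails to be $N$-typical for a proportion greater than $\log^{-3m-4}N$ of the elements of $\mathcal T_J$. Apply Markov's inequality to each $D_s^{(2^{-s})}$, with this proportion divided by $2s^2$. We find that $\mathcal E_N$ is covered by arcs $I$ with $\sum h(|I|)\ls1/\log N$. Put $X=\{x:\th_a(x)\in\Theta\setminus\mathcal E_N\}$.

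\smallskip
{\em Step 3: trials.} A trial with parameters $(n,y)$ starts after $i_0\ge C_1n$ pieces and uses the next $C_1n$ pieces. We take $C_1$ so large that $(C_1-2)n$ pieces have depth at least $n$. If $[w^{i_0}]$ meets $X$, choose $\th\in\th_a(X\cap[w^{i_0}])$. Let $w=w^i$ for the first $i\in[i_0+n,i_0+2n)$ with $\th_w$ typical. The trial succeeds if this $i$ exists and the next cylinder of relative depth $n$ meets the set given by Proposition \ref{dens}(a) for $\th_w$.

On $\Lam_w$ we have $|\th_a-\th|\ls2^{-n}$. So a success gives $r\asymp\lam_w2^{-j}$, with $0\le j\le n$, such that
\begin{equation}\label{succ}
\mu\{x'\in[w]:\ |\th_a(x')-\th_a(x)|\le r\}\gtrsim ynr .
\end{equation}
Suppose that the trial ends by time $J\ls n\log^3N$. Given $w^{i_0}$, the expected number of $i\in[i_0+n,i_0+2n)$ with $(i,\zeta_i)\in\mathcal T_J$ and $\th_{w^i}$ not typical is
$$
\ls n^{-e/2}\,\#\mathcal T_J\,\log^{-3m-4}N=o(n).
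$$
Hence, with conditional probability at least $\frac14e^{-300y/\beta}$, the trial succeeds or the walk leaves $\mathcal T_J$.

The first series has one trial for each dyadic $n\in[\sqrt N,N]$, with $i_0=C_1n$ and $y=\frac\beta{600}\log\log N$. It is followed by a second series of $\lfloor\log^2N\rfloor$ consecutive trials, with dyadic $n\asymp N\log^{-3}N$ and $y=1$. For $l=1,2$, consider the cylinders at the end of series $l$ that meet $X$. Let $Y_l$ be the union of those on which this series had no success or the exceptional event of Step 2 has occurred. Then
$$
\mu(Y_1)\ls e^{-c\sqrt{\log N}},\qquad\mu(Y_2)\ls N^{-10}.
$$

\smallskip
{\em Step 4: covering.} If $x\in X\setminus Y_1$, then \eqref{succ} gives an arc centered at $\th_a(x)$, of radius $r$, with $\th_a\nu$-mass $\gtrsim h(r)$. If $x\in X\cap Y_1\setminus Y_2$, it gives such an arc with mass $\gtrsim h(r)\log^{-4}N$ for the image of $\mu|_{Y_1}$. By the $5r$-covering lemma, these two parts of $\th_a(X)$ have covers with $h$-sums $O(1)$ and $o(1)$.

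For the cylinders forming $Y_2$, Cauchy--Schwarz gives $\sum h(C\lam_w)\ls\sum\lam_wd(w)^2\ls N^2\mu(Y_2)^{1/2}$. Thus $\th_a(\Lam)\cap\Theta\setminus\mathcal E_N$ has a cover with bounded $h$-sum, and with mesh tending to zero as $N\to\infty$. Along a sparse sequence of $N$ we have $\Hk^h(\limsup\mathcal E_N)=0$. The upper bound follows. \qed

\subsection*{Proof of the lower bound in Theorem \ref{main}}

{\sc Claim.} {\em For almost every $x\in X_0$, the averages $\frac1n\sum_{i<n}\sig_s(\th_a(x)_{x_1\dots x_i})$ have a positive finite limit as $n,s\to\infty$.}

\smallskip
The random walk $O_{x_1\dots x_i}$ is almost surely equidistributed in the closure of $\G$. So for fixed $s$ the averages converge to the mean of $\sig_s$ over the closed orbit of $\th_a(x)$. Let $M_s(\th,x)=\sup_n\frac1n\sum_{i<n}\osc_s(\th_{x_1\dots x_i})$. By Lemma \ref{pair} and the maximal ergodic theorem, $M_s\le2^{-cs}$ outside a set of $d\th\,d\mu$-measure $O(2^{-cs})$. Also $M_s$ is $C4^s$-Lipschitz in $\th$.

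Condition on $x|k$ for a dyadic $k\in[3s,6s)$. Apply \eqref{transfer} to the $O(s)$ terms before depth $k$, and Lemma \ref{apriori} to the rest. This gives $M_s(\th_a(x),x)\ls2^{-cs}$ outside a subset of $X_0$ of measure $O(2^{-cs})$. Hence, almost surely, the convergence is uniform in $s$ and the limit is finite. It is positive if $\G$ is infinite. If $\G$ is finite, it is positive by Lemma \ref{pair}, since by \eqref{transfer} the image of $\mu|_{X_0}$ vanishes on sets of dimension less than one. This proves the claim.

\smallskip
Let $J_1$ be large, $J_{i+1}=\lceil J_i^{1.001}\rceil$ and $N_i=4J_{i+2}$, so that $J_i\ge N_i^{0.99}$. By \eqref{transfer} and Borel--Cantelli, almost every $x\in X_0$ has two further properties. The direction $O_{x|J_i}^{-1}\th_a(x)$ is $N_i$-typical for large $i$, and Lemma \ref{persp} applies to $a'=S_w^{-1}a$ for all long prefixes $w$ of $x$. Choose $X_1\subset X_0$ of positive measure on which these properties and the Claim hold uniformly.

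Let $i$ be large and let $w\in\Wk(J_i)$ meet $X_1$. Proposition \ref{dens}(b) applies with $N=N_i$, $F=\pm F_{S_w^{-1}a}$, $X=\{x:wx\in X_1\}$ and any dyadic $n\in[J_{i+1},N_i]$. The sets removed for all these $w$ and $n$ have total measure $O(1/\log N_i)$, which is summable in $i$. So for some $i_0$ there is $X_2\subset X_1$ of positive measure, lying in one cylinder of $\Wk(J_{i_0})$, no point of which is removed for $i\ge i_0$.

By \eqref{sep}, with $J_{i+2}/4<n\le J_{i+2}/2$, two points of $X_2$ that agree to depth $J_i$ but not to depth $J_{i+1}$ have $\th_a$-images more than $2^{-J_{i+2}}$ apart. Let $x\in X_2$, $i\ge i_0$ and $2^{-J_{i+2}}\le r\le2^{-J_{i+1}}$. Then $X_2\cap\th_a^{-1}B(\th_a(x),r)\subset[x|J_i]$. By \eqref{frost}, with $n/4<\log_2(1/r)\le n/2$, this set has measure $\ls h(r)$. The mass distribution principle gives $\Hk^h(\th_a(\Lam))>0$. \qed

\section{Proof of the Pair Lemma \ref{pair} and of Lemma \ref{apriori}}

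The first lemma combines the bootstrapping of Orponen, Shmerkin and Wang \cite{OSW} with linearization over several scales, as in \cite{HS}.

\begin{lemma}\label{thin}
For each $s<1$ there is $c>0$ such that $\nu(\th_a^{-1}E)\ls_s|a|r^c$ whenever $|a|\ge4$ and $E$ is a union of at most $r^{-s}$ arcs of length $r$.
\end{lemma}

\begin{proof}
For small $s$ this follows from \eqref{reg}. We assume it for $s$ and prove it for $s'<(1+s)/2$. Choose $b<(1+s)/2$ and an integer $l$ with $b(1-2^{-l})>s'$. Write $r=2^{-k}$ and consider $F_a$ on the windows $[i,2i]$, $i=k/2,\dots,k/2^l$.

Let $\delta=2^{-i}$. Sort the arcs of Theorem \ref{proj} by length, apply the hypothesis, and sum over the $i^C$ types. We find that $O_{x|i}^{-1}\th_a(x)$ is poor with probability $\ls|a|\delta^c$. In a cylinder having a direction that is not poor, (W2) shows that the $C\delta^{b-1}$-heavy points have relative measure at most $\delta^\eps$. By (W1), the points that are light on all windows give mass $\ls|a|r^{b(1-2^{-l})}$ to each arc of length $r$. This proves the statement for $s'$. Now iterate.
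\end{proof}

For $u\in\Wk(t-W)$ and a type $A$, put the mass $\lam_{u'}/\lam_u$ at $2^{t-W}(b_{u'}-b_u)$ for each $u'\in\Wk(t)$ of type $A$ extending $u$. We call this measure a {\em pattern of depth $W$}. It depends on $u$ only through its type, and is a linear image of one of the measures
$$
\nu^{t'}_{A'}=\sum\{\lam_z\delta_{b_z}:z\in\Wk(t'),\ A_z=A'\},\qquad W+\log_2\lam_{\min}\le t'\le W .
$$
Summing over these $W^C$ measures $\alpha$ and over $\alpha=\nu$, define
$$
\Upsilon_W(\th)=\sum_\alpha\int_\R\omega(2^{-W}\xi)|\widehat\alpha(\xi\th)|^4\,d\xi,\qquad\omega(\xi)=\min(\xi^2,\xi^{-4}).
$$
By \eqref{energy}, the integral of $|\widehat\alpha|^4$ over any disc of radius $2^W$ is $O(2^{(1-c)W})$. In polar coordinates this gives $\|\Upsilon_W\|_1\ls2^{-cW}$. Moreover, $\Upsilon_W$ has Lipschitz constant $O(5^W)$.

\begin{lemma}\label{cancel}
Let $t\ge W$, $8\le R\le2^W$ and $\zeta\in\R^2$. For $u,v\in\Wk(t-W)$ put
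$$
\Gamma_{u,v}(\th)=\sum_{A,A'}\sup_{G\in\Gk_R}\Big|\sum\lam_{u'}\lam_{v'}2^tG\big(2^tp_\th(b_{u'}-b_{v'}+\zeta)\big)\Big|,
$$
where $u',v'\in\Wk(t)$ extend $u,v$ and have types $A,A'$. Then the sum of $\|\Gamma_{u,v}\|_1$ over the pairs with $|b_u-b_v+\zeta|\ge2^{4W-t}$ is $\ls(Rt)^C2^{-cW}$.
\end{lemma}

\begin{proof}
Fix all the types, let $\alpha,\alpha'$ be the two patterns, and put
$$
\Gamma_\th(s)=\sup_{G\in\Gk_R}\Big|\iint2^WG\big(2^W(s+p_\th(x-y))\big)\,d\alpha\,d\alpha'\Big| .
$$
This vanishes for $|s|>3$, is $C4^W$-Lipschitz in $\th$, and satisfies $\int\Gamma_\th\,ds\ls R^2$. We have $|G-G*\varphi_l|\le2^{-l}$, and $G*\varphi_l$ is the convolution of $\varphi_l'$ with a function of $L^1$ norm $O(R^3)$. So Cauchy--Schwarz and Plancherel give
$$
\int\Gamma_\th\,ds\ls2^{-l}R+8^lR^3\big(\Upsilon_W(\th_u)+\Upsilon_W(\th_v)\big)^{1/2}.
$$
Take $l$ to be a small multiple of $W$. Then $\int\Gamma_\th\,ds\ls R^32^{-cW}$ outside a union $E$ of $O(2^{(3-c)W})$ arcs of length $2^{-3W}$.

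Let $z=b_u-b_v+\zeta$. Only directions within $C2^{-3W}$ of a normal $\th$ to $z$ contribute to $\Gamma_{u,v}$. Changing the variable to $s=2^{t-W}p_\th z$, we bound the contribution by
$$
C\lam_u\lam_v|z|^{-1}\Big(\int\Gamma_\th\,ds+2^{-W}\Big).
$$
The weights $\lam_u\lam_v/|z|$ have sum $O(t)$. Fix $v$ and one of the $O(t)$ ranges $|z|\asymp\rho$. The corresponding $\Lam_u$ lie in $O(1)$ cylinders of $\Wk(\log_2(10/\rho))$. Apply Lemma \ref{thin} to these cylinders, viewed from $b_v-\zeta$. It shows that the $u$ with normal in $E$ have $\sum\lam_u\ls\rho2^{-cW}$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{pair}]
Take $\zeta=0$, $W=t/8$ and $R=2^{c_0t}$ with $c_0$ small. Use Lemma \ref{cancel}, and estimate the pairs at distance $O(2^{-t/2})$ by \eqref{bdry}. We get
\begin{equation}\label{xi}
\Xi_t:=\sum_{u_1\ne v_1}\Gamma_{u,v}\qquad\text{satisfies}\qquad\|\Xi_t\|_1\ls2^{-ct}.
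\end{equation}
Clearly $\disc_t(p_\th)\le\Xi_t(\th)$. For $t\le t'\le t+1$, the average of $\psi_{t'}-\psi_t$ over a pair of cylinders of $\Wk(t)$ is a rescaled element of $C\Gk_8$ depending only on their types. Hence $\osc_t(\th)\ls\disc_t(p_\th)$, which proves the first assertion.

By interpolation, $\|\osc_s\|_p\ls2^{-3c_1s}$ for some $p>1$ and $0<c_1<\frac12$. Put $\sig^*=1+\sum_{s\ge0}2^{c_1s}\osc_s\in L^p$. For $t'\ge t\ge0$, using \eqref{tree},
\begin{equation}\label{star}
\sig_t\ls\sig^*,\qquad|\sig_{t'}-\sig_t|\ls2^{-c_1t}\sig^*,\qquad V_t(\th)\ls\sum_{d(w)\le t}\lam_w\sig^*(\th_w).
\end{equation}
The set $\{\osc_s>2^{-2c_1s}\}$ is covered by $O(2^{(3-c_1)s})$ arcs of length $2^{-3s}$. Thus $\{\sig^*=\infty\}$ has dimension less than one.

Let $\G$ be finite. It remains to treat the $\th$ on whose orbit $\sig^*<\infty$ and $\sig_t\to0$. By \eqref{tree} and \eqref{star}, $V_t$ is bounded on such an orbit. So each $p_{O\th}\nu$ has a density $f_{O\th}\in L^2$, and the projections of $\mu_u,\mu_v$ are orthogonal whenever $[u]\cap[v]=\emptyset$. Since $L^2$ is separable, these $\th$ are covered by countably many sets
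$$
Y=\{\th:\ \|f_{O\th}-f_{O\th^*}\|_2<\eta(\th^*)\text{ for all }O\in\G\},
$$
where $\eta(\th^*)$ is as small as we wish. We show that $Y$ is uniformly porous, and hence of dimension less than one.

Let $\th^0\in S^1$ and let $r$ be small. As $\Lam$ is not contained in a Lipschitz graph, there are $x\ne y$ in $\Lam$ with $|p_{\th^0}(x-y)|\le r|x-y|$. Take cylinders $\Lam_u\ni x$ and $\Lam_v\ni y$ of size comparable to $r|x-y|$. On $B(\th^0,Cr)$, the function $s(\th)=p_\th(b_u-b_v)/\lam_u$ crosses a large fixed interval centered at 0 with speed $\asymp1/r$. For $\th\in Y$, orthogonality says that
$$
\int f_{\th_u}(z)\,f_{\th_v}\big((z+s)\lam_u/\lam_v\big)\,dz=0\qquad\text{at }s=s(\th).
$$
With $\th^*$ in place of $\th$, these functions of $s$ are equicontinuous, have bounded support and have integrals $\asymp1$. Each therefore exceeds $c$ on an interval whose length depends only on $\th^*$. If $\eta(\th^*)$ is small, $s(\th)$ avoids this interval for $\th\in Y$. This is the required porosity.
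\end{proof}

\begin{proof}[Proof of Lemma \ref{apriori}]
Apply Lemma \ref{thin} to the rotated copies of the sets $\{\osc_s>2^{-2c_1s}\}$ with $s\ge C\log k$. Outside a set of $x$ of measure $O(1/k)$, we get $\sig_t(\th_a(x)_w)\le k^C$ for all $t$ and all $w$ of depth at most $3k$. By \eqref{tree} and (W2), the points that are $k^{C}$-heavy for $F_a$ on $[k,2k]$ have measure $O(1/k)$, for a larger $C$. Let $X_0$ consist of the points that are light for all dyadic $k\ge k_0$, and apply (W1).
\end{proof}

We also need a tail bound for $f_\ell(\th,z)=2^\ell\nu\{x:|p_\th x-z|\le2^{-\ell}\}$.

\begin{lemma}\label{tail}
For $\ell,s\ge4$ we have $\iint(f_\ell-2^{Cs\log\ell})_+^2\,dz\,d\th\ls\ell^C2^{-cs}$.
\end{lemma}

\begin{proof}
Let $K=2^s$. For an integer $i\in[0,\ell]$, cut $[0,\ell]$ into windows at $i$ and at the points $i+(3/2)^ls$, $l\ge0$. Call $x$ tame if, for some $i$, it is $K$-light for $p_\th$ on all of these windows. By (W1), tame points contribute at most $2^{Cs\log\ell}$ to $f_\ell$. So we must bound $2^\ell$ times the measure of the triples $(\th,x,y)$ with $x$ not tame and $|p_\th(x-y)|\le2^{1-\ell}$.

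Let $w=x\wedge y$ and use $i=\min(\ell,\lfloor d(w)\rfloor)$. The case $i=\ell$ contributes $\ls\|V_\ell\|_1/K$. Let $i<\ell$. By (W2) and H\"older's inequality, the window $[0,i]$ contributes
$$
\ls\sum_{d(w)<\ell}\lam_w\int1_{\{[w]\text{ contains a point heavy on }[0,i]\}}\,\sig^*(\th_w)\,d\th\ls\ell^CK^{-c}.
$$
No point is heavy on $[i,i+s]$. Every other window starts at $i+b$, with $b\ge s$, and has length at most $b/2$. By \eqref{bdry}, the pairs with $|x-y|\le C\lam_w2^{-b/2}$ contribute $\ls\lam_w2^{-cb}$. For the remaining pairs, $y$ and $u=x|(i+b)$ determine $\pm\th$ to within $C2^{-b/2}$. Also, $2^l|\{\th:|p_\th(x-y)|\le2^{1-l}\}|\asymp|x-y|^{-1}$ both for $l=\ell$ and for $l=i+b$. Applying (W2) inside $[u]$, we bound their contribution by
$$
C\lam_w\int\sig^*(\th_w)\max_u\min\big(1,V_\ell(\th_u)/K\big)\,d\th\ls\lam_w\ell^CK^{-c}.
$$
It remains to sum over $w$ and over the windows.
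\end{proof}

\section{Proof of the Perspective Lemma \ref{persp}}

Two cylinders on one line of sight are seen with slightly different magnifications. We show that their images can be correlated only for a few values of the ratio of magnifications, and that few pairs of cylinders realize these values.

Write $F=F_{a'}$ and absorb $\rho$ into the test functions, which now lie in $C\Gk_{16}$. For a small constant $\eps$ put
$$
\ell=\lfloor\eps^2j\rfloor,\qquad k=\lfloor\eps j\rfloor,\qquad W=j+k,\qquad M=2^{\sqrt j}.
$$
We shall impose conditions on a direction $\th$ which fail on a set of length at most $2^{-j^{1/3}}$, and prove the estimate whenever $|\th_{a'}(0)-\th|\le2^{-j}$ for some such $\th$. This suffices. Below, $\th'$ denotes a direction within $C2^{-j}$ of $\th$. Only $j^C$ types and patterns occur, and each condition is imposed for all of them.

\smallskip
{\em Step 1: the range $t\le j+3k$.} On a cylinder of $\Wk(7t/8)$, the function $F-p_\th$ is constant up to $O(2^{-j-7t/8})$. The constants for different cylinders differ by $O(2^{-j})$. This shift is absorbed by the class $\Gk_R$ in \eqref{xi} if $\eps$ is small. Hence $\disc_t(\rho F)\ls\Xi_t(\th)+2^{-j/2}V_t(\th)$, and Markov's inequality settles this range. From now on $t>j+3k$.

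\smallskip
{\em Step 2: three conditions.} With $r=2^{-k/2}$, we require
\begin{gather}
V_W(\th'_u)\le M\quad\text{for all }\th',\qquad\int(f_\ell(\th_u,z)-2^{\eps\ell})_+^2\,dz\le2^{-j^{0.98}},\label{c12}\\
r^{-1}\mu^2\{x_1\ne y_1,\ |x-y-z|\le Cr\}\le r^c\quad\text{for all }z\perp\th .\label{c3}
\end{gather}
By \eqref{tree} and Lemma \ref{pair}, $V_W$ is bounded by $C\sum_{d(w)\le W}\lam_wV_{j/4}(\th_w)$ plus a function of $L^1$ norm $O(2^{-cj})$. The sum varies by a bounded factor on arcs of length $2^{-j}$, and $V_W$ does so on arcs of length $2^{-W}$. So the first condition fails on length at most $j^C(M^{-1}+2^{k-cj})$. The second is handled by Lemma \ref{tail}, with $s$ a small multiple of $\ell/\log\ell$.

For $|z|\le r^{c'}$, \eqref{c3} follows from \eqref{bdry}. By \eqref{energy}, if $c,c'$ are small, all $z\in\R^2$ violating the inequality in \eqref{c3} lie in $O(r^{2c'-1})$ discs of radius $r$. Those with $|z|>r^{c'}$ exclude directions of total length $O(r^{c'})$.

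\smallskip
{\em Step 3: linearization.} Say that $u,v\in\Wk(i)$ {\em collide} if $u_1\ne v_1$ and $|F(b_u)-F(b_v)|\le16\cdot2^{-i}$. Give such a pair the weight $2^i\lam_u\lam_v$. By Cauchy--Schwarz and \eqref{c12}, passing from a pair to its colliding descendants at most $j/2$ levels deeper multiplies the total weight by $O(M)$. Over the whole range of depths the factor is at most $2^{j^{0.6}}$.

Let $u,v\in\Wk(t-W)$ collide, and put $\th'=\th_{a'}(b_u)$. On $\Lam_u$ and on $\Lam_v$, $F$ is an affine function of $p_{\th'}x$, up to an error $O(2^{-j}4^{W-t})=O(2^{-t-k})$. The ratio of the two slopes is $1+\delta$, where
\begin{equation}\label{delta}
\delta=\frac{|b_u-a'|}{|b_v-a'|}-1=\pm\frac{p_{\th^\perp}(b_u-b_v)}{|a'|}+O(4^{-j}).
\end{equation}
So, for fixed types, the pair contributes to $\disc_t$ at most its weight times $|\mathcal C|+O(2^{-k}M)$, where
$$
\mathcal C=\iint2^WG\big(2^W(s+p_{\th'}x-(1+\delta)p_{\th'}y)\big)\,d\alpha_1(x)\,d\alpha_2(y).
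$$
Here $\alpha_1,\alpha_2$ are patterns of depth $W$, $|s|\ls1$ and $G\in C\Gk_{32}$.

\smallskip
{\sc Claim.} {\em There is a union $\mathcal D$ of $2^{3\ell}$ intervals of length $2^{-j}r$, depending only on $\th$ and $j$, such that $|\mathcal C|\le2^{-j^{0.98}/11}$ whenever $\delta\notin\mathcal D$.}

\smallskip
By \eqref{delta} and \eqref{c3}, the ancestors at depth $k/2$ of the pairs with $\delta\in\mathcal D$ have weight $\ls2^{3\ell}r^c$. The Claim therefore gives
$$
\disc_t(\rho F)\le M^C2^{j^{0.6}}\big(2^{-j^{0.98}/11}+2^{3\ell}r^c\big)\le2^{-j^{0.97}},
$$
which proves the lemma. It remains to prove the Claim.

\smallskip
{\em Step 4: eliminating $s$ and $G$.} Each $\alpha_i$ is a sum of $j^C$ convolutions $m_i*\alpha_i'$, where $m_i$ is a pattern of depth $\ell$ and $\alpha_i'$ is a pattern of depth $W-\ell$ shrunk by $2^{-\ell}$. We treat one term of each sum. Choose $s_0\in2^{-\ell}\mathbb Z$ nearest to $s$. Only the pairs $(x,y)$ of atoms of $m_1,m_2$ with $|s_0+p_\th(x-y)|\le C2^{-\ell}$ contribute. Let $\pi$ be $2^\ell m_1\times m_2$ restricted to these pairs. Its mass is $O(M)$.

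Fix $G_0\in C\Gk_4$ with $\widehat G_0(\xi)\asymp\min(\xi^2,\xi^{-2})$. For instance, average the autocorrelation of $1_{[0,b]}-1_{[-b,0]}$ over $b\in[1,2]$. The function
$$
\mathcal A_{\th'}(z)=2^{-\ell}\iint2^WG_0\big(2^W(z+p_{\th'}(x-y))\big)\,d\alpha_1'\,d\alpha_1'
$$
is positive definite and $O(M)$. Write $\mathcal C$ as a Fourier integral and apply Cauchy--Schwarz with the weight $\widehat G_0$, separating the factor $\widehat G\,\widehat{\alpha_2'}$ from the rest. The suprema of $|\widehat G|^2/\widehat G_0$ over unit intervals have bounded sum, because $G'$ is bounded and compactly supported. Also $\int_I|\widehat{\alpha_2'}(\xi\th')|^2d\xi\ls2^\ell M$ when $|I|=2^W$. We obtain
\begin{equation}\label{hilbert}
|\mathcal C|^2\ls M\iint\big|\mathcal A_{\th'}\big(p_{\th'}(x-x'-(1+\delta)(y-y'))\big)\big|\,d\pi(x,y)\,d\pi(x',y').
\end{equation}

\smallskip
{\em Step 5: eliminating $\th'$.} Let $\zeta=x-x'-(1+\delta)(y-y')$. Split $\mathcal A_{\th'}(p_{\th'}\zeta)$ as in Lemma \ref{cancel}, with $j/20$ in place of $W$. The far pairs give a function of $\th'$ of $L^1$ norm $O(2^{-cj})$. The near pairs are at distance $O(2^{j/5-W})$, so by \eqref{reg} they give a function with Lipschitz constant $O(2^{2j/5})$.

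Let $(\th'-\th,\delta)$ run through a $2^{-W-k}$-net, which has $O(2^{4k})$ points, and consider all $O(2^{4\ell})$ quadruples of atoms. Excluding $\th$ from a set of length $j^C2^{5k+4\ell-cj}$, we make all the far parts at most $2^{-k}$. By \eqref{c12}, moving to the nearest net point costs $O(2^{-k}M)$. So we may replace $\th'$ by $\th$ in \eqref{hilbert}, with error $M^C2^{-k}$. Denote the resulting double integral by $\Psi(\delta)$.

\smallskip
{\em Step 6: small shifts.} We show that for $2^{-j}r\le|\eta|\ls2^{-j}$,
\begin{equation}\label{shift}
\int_{-4}^4\sup_{|z'-z|\le2^{-\ell}}|\mathcal A_\th(\eta z')|\,dz\le M^C2^{-c\ell}.
\end{equation}
Cut $\alpha_1'$ into pieces of size $2^{W'-W}\asymp|\eta|$, where $W'\ge k/2-1$ is an integer. By \eqref{c12}, it suffices to bound $\int\sup_{|s'-s|\le2^{-\ell}}|\mathcal C(s')|\,ds$ for patterns of depth $W'$, with $\delta=0$ and $\th'=\th$.

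Apply \eqref{hilbert} to these patterns. If $|x-x'-y+y'|\ge C2^{-\ell}$, the integrand has $L^1(d\th)$ norm $O(2^{-ck})$, by Lemma \ref{cancel} with $k/10$ in place of $W$. Since $\ell\le2\eps k$, we may require all these terms to be at most $2^{-\ell}$. Each remaining quadruple occurs for $O(1)$ values of $s_0$. By \eqref{energy} and Cauchy--Schwarz, their $\pi\times\pi$ mass is $O(2^{-c\ell})$ on average over $s_0$. This proves \eqref{shift}.

\smallskip
{\em Step 7: counting $\delta$.} Let $\delta_1,\dots,\delta_Q$ be $2^{-j}r$-separated, where $Q=2^\ell$. Positive definiteness gives
$$
\Big(\sum_i|\mathcal A_\th(z_i)|\Big)^2\le\mathcal A_\th(0)\sum_{i,i'}|\mathcal A_\th(z_i-z_{i'})|
$$
for any numbers $z_i$. Therefore
$$
\Big(\frac1Q\sum_i\Psi(\delta_i)\Big)^2\le M^C\Big(\frac1Q+\max_{i\ne i'}\iint\big|\mathcal A_\th\big((\delta_i-\delta_{i'})p_\th(y-y')\big)\big|\,d\pi\,d\pi\Big).
$$
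Remove the pairs $(x,y)$ at which one of the two projected densities, at scale $2^{-\ell}$, exceeds $C2^{\eps\ell}$. By \eqref{c12} and Cauchy--Schwarz, they have $\pi$-mass $\ls M2^{-j^{0.98}/2}$. For the remaining part of $\pi$, the distribution of $p_\th y$ has density $O(2^{2\eps\ell})$ at this scale. So \eqref{shift} shows that some $\Psi(\delta_i)$ is at most $2^{-j^{0.98}/5}$.

Thus $\{\Psi>2^{-j^{0.98}/5}\}$ is covered by $2Q$ intervals of length $2^{-j}r$. Taking the union over the $O(2^\ell)$ values of $s_0$ and over the patterns proves the Claim. \qed

\section{Proof of Proposition \ref{dens}}

Put $R_N=\log^{A_0+1}N$, and choose $B_0$ so that $2^{-c_1B_0\log\log N}R_N\le\log^{-10}N$. Put
$$
t_0=\lceil\log^2N\rceil,\qquad L=\lceil\log^3N\rceil,\qquad\ell_0=T^B,\qquad\eps=1/(T\log^3N),
$$
and $U(\th)=\sum_{0\le i\le\ell_0}\int(f_i(\th,z)-N^{1/5})_+^2\,dz$. Call $\th$ {\em $N$-typical} if, for all dyadic $n\in[\sqrt N,N]$:
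\begin{itemize}
\item[(T1)] $\sum_{d(w)\le2n}\lam_w\sig^*(\th_w)^p\le R_N^pn$;
\item[(T2)] $\sum_{d(w)\le2n}\lam_wU(\th'_w)\le n\ell_0^{-2}$ for some $\th'$ within $2^{-\ell_0}$ of $\th$;
\item[(T3)] $\Upsilon_{t_0}(\th_w)\le N^{-100}$ and $\disc_t(p_{\th_w})\le2^{-t^{0.95}}$ whenever $d(w)\le2N$ and $t_0\le t\le N$.
\end{itemize}
If (T1) fails, then $(n^{-1}\sum\lam_w\osc_s(\th_w)^p)^{1/p}\gtrsim R_N2^{-2c_1s}$ for some $s$. This persists on a $2^{-3s}$-neighborhood, and holds on length $O(R_N^{-1}2^{-c_1s})$. The set where (T2) fails has a $2^{-\ell_0}$-neighborhood of length $O(2^{-c\sqrt{\log N}})$, by Lemma \ref{tail} with $s=\sqrt{\log N}$. For (T3), use the $L^1$ bounds and the Lipschitz constants $O(5^t)$. Hence the directions that are not typical form an $N$-small set if $\kappa<1/(2B^2)$.

Fix a typical $\th$, a dyadic $n\in[\sqrt N,N]$, and $F$ with $|\nabla F-\th|\le2^{-N^{0.98}}$. Let $s_0$ be distributed by Lebesgue measure on $\R$, let $s_j=s_0+\xi_1+\dots+\xi_j$, and let $\Fk_j$ be generated by $s_0,\dots,s_j$. We write $\mathbb P$ and $\E$ for this measure and its integral. For a measure $\alpha$ on $\Sigma$, put
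$$
Z_j(\alpha)=\int\varphi_j(s_j-F(x))\,d\alpha(x),\qquad D_j(\alpha)=Z_{j+1}(\alpha)-Z_j(\alpha).
$$
Then $Z_j(\alpha)$ is a martingale, vanishing unless $s_0$ lies in a bounded interval. For $\mathcal B\in\Fk_j$,
\begin{equation}\label{bias}
\E[Z_j(\alpha);\mathcal B]=\int\mathbb P_x(\mathcal B)\,d\alpha(x),
\end{equation}
where under $\mathbb P_x$ the path is $s_j=F(x)-\sum_{i>j}\xi_i$.

From now on $k$ is a multiple of $T$, and sums over $k$ are over $0\le k\le n-T$. Let
$$
g_k(x)=\sum\{g(\th_w):\ w\preceq x,\ k+L\le d(w)<k+T-L\}\le T^2 .
$$
Weights $\gamma_k:\Sigma\to[0,1]$ are {\em admissible} if three conditions hold: $\gamma_k(x)$ depends only on $x|(k-L)$; it vanishes when $x$ has an irregular prefix of depth less than $k-N^{0.95}$; and $\max\gamma_k\le(1+\eps)\min\gamma_k$ on each cylinder of $\Wk(k-5N^{0.9})$. Put
$$
\Delta_k=(Z_{k+T}-Z_k)(\gamma_k\mu),\qquad\Delta_k^*=\max_{k\le j\le k+T}|(Z_j-Z_k)(\gamma_k\mu)| .
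$$
The next lemma says that the martingale has the variance of a branching process and has no large jumps.

\begin{lemma}[Block Lemma]\label{block}
For admissible weights,
\begin{gather}
\sum_k\E\big|\E(\Delta_k^2|\Fk_k)-Z_k(\gamma_k^2g_k\mu)\big|\ls n\log^{-10}N,\label{B1}\\
\sum_k\E\big(\Delta_k^*-(Z_k(\gamma_k\mu)+n)\log^{-2}N\big)_+^2\ls n\log^{-10}N.\label{B2}
\end{gather}
In \eqref{B1} one may replace $g_k$ by its averages over the cylinders of $\Wk(k+L)$.
\end{lemma}

\begin{proof}
Let $k\le j<k+T$ and $\gamma=\gamma_k$. We consider only words $w$ with $\gamma\not\equiv0$ on $[w]$.

\smallskip
{\em Step 1: pairs.} For $t_0\le t\le k+T-d(w)$ we have $\disc_t(F_w)\le2^{1-t^{0.95}}$. This follows from (T3) if $t\le2N^{0.95}$, and from regularity otherwise. Let $\sig_t^w$ be defined like $\sig_t$, with $F_w$ in place of $p_\th$. Averaging over cylinders as in the proof of Lemma \ref{pair} gives
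$|\sig^w_{t+1}-\sig^w_t|\ls\disc_t(F_w)+2^{-N^{0.98}}\sig^w_{t-3}$.
By induction from $t_0$,
\begin{equation}\label{mass}
\sig_t^w\ls\sig^*(\th_w)\qquad\text{for }t\le k+T-d(w).
\end{equation}
If $w$ is regular, this holds for all $t\le N$. In particular $\E Z_j(\gamma\mu)^2\ls R_Nn$. It also follows that, in terms involving one or two cylinders $u$ of depth at least $k-5N^{0.9}$, we may replace $F$ on $\Lam_u$ by $F(b_u)+p_\th(x-b_u)$, with total error $O(N^{-100})$. We do so without comment.

Let $G_{A,A'}\ge0$ be supported in $[-4,4]$, with Lipschitz constants at most $K$ and integrals at most $\eta$. If $q\le k+T$ and $t=\lfloor q-d(w)\rfloor\ge t_0$, then
\begin{equation}\label{equi}
\sum_{\substack{u,v\in\Wk(q)\\u\wedge v=w}}\lam_u\lam_v2^qG_{A_u,A_v}\big(2^q(F(b_u)-F(b_v))\big)\ls\lam_w\sig^*(\th_w)\big(\eta+K2^{-t^{0.95}}\big).
\end{equation}
To see this, group the pairs by their ancestors at relative depth $t$, subtract a multiple of $\psi_0$ to obtain test functions in $CK\Gk_8$, and use \eqref{mass}.

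Fix $\xi_{j+1}$ and regard $D_j$ as a function of $s_j$, with Lebesgue inner product and norm. For $u,v\in\Wk(j-t_0)$, the quantity $|\langle D_j\mu_u,D_j\mu_v\rangle|$ has the form of a summand in \eqref{equi}. Here $K\ls4^{t_0}$, and $\eta\ls N^{-50}$ by Plancherel and (T3). Hence
\begin{equation}\label{orth}
\sum_{u\ne v\in\Wk(j-L)}|\langle D_j\mu_u,D_j\mu_v\rangle|\ls N^{-40}.
\end{equation}
The diagonal terms satisfy $\|D_j\mu_v\|^2\ls\lam_vV_L(\th_v)$. By \eqref{star}, (T1) and H\"older's inequality, any set of pairs $(j,v)$ with $j\le n$ and $v\in\Wk(j-L)$ satisfies
\begin{equation}\label{holder}
\sum\lam_vV_L(\th_v)\ls L^2R_Nn\Big(\frac1n\sum\lam_v\Big)^{1-1/p}.
\end{equation}

\smallskip
{\em Step 2: the variance.} We have $\E(\Delta_k^2|\Fk_k)=\sum_j\E(D_j(\gamma\mu)^2|\Fk_k)$. By \eqref{orth} and \eqref{holder}, the steps $j<k+2L$ give an acceptable error if $B$ is large.

For the other steps, expand the square over pairs $u,v\in\Wk(k+L)$. Given $\Fk_k$, the density of $s_j$ is $C4^k$-Lipschitz and lies within $C4^k2^{-j}$ of $\varphi_k(\cdot-s_k)$. On the support of $D_j\mu_u$ we replace it by $Z_k(\mu_u)/\lam_u$. The $L^1$ error is $\ls2^{-L}R_Nn$ for each $j$. The terms with $u\ne v$ are negligible by \eqref{orth}. Summing the others over $j$ leaves
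$$
\sum_u\gamma(u)^2Z_k(\mu_u)\,\big(V_{k+T-d(u)}-V_{k+2L-d(u)}\big)(\th_u).
$$
Expand the first $V$ by \eqref{tree} down to the absolute depth $k+T-L$. The remainder of this expansion and the second $V$ are acceptable errors, by \eqref{holder}. By \eqref{star}, (T1) and the choice of $B_0$, each $\sig_t$ in the expansion may be replaced by $g$. This gives \eqref{B1} with the averaged $g_k$. Undoing the averaging costs $O(2^{-L}T^2)$ in $L^1$ for each $k$.

\smallskip
{\em Step 3: unbalanced cylinders are rare.} Put $\bar Z=Z_j+Z_{j+1}$ and
$$
H(\alpha)=(|D_j\alpha|-\eps\bar Z\alpha)_+,\qquad H'(\alpha)=(|D_j\alpha|-2\eps\bar Z\alpha)_+ .
$$
Both are subadditive. Admissibility gives $H'(\gamma\mu_u)\le H(\mu_u)$ if $d(u)\ge k-5N^{0.9}$.

For $\ell\in\{2\ell_0,4\ell_0,\dots\}$ with $\ell<2j$, put $W=\lceil\ell^{0.9}\rceil$ and $q=W(\lfloor j/W\rfloor-1)$. Given $\xi_{j+1}$, call $u\in\Wk(q)$ {\em bad} if $\int H(\mu_u)\,ds_j>\lam_u\ell^{-2/3}$, and {\em good} otherwise. This depends only on the type of $u$. We use the elementary inequality
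$$
(|z'-z|-\eps(z+z'))_+\le2\eps^{-1}\big(z'\log(z'/z)-z'+z\big).
$$
It bounds the sum of $\E H(\mu_u)$, over the $j$ with a given $q$, by $2\eps^{-1}$ times the total increment of $\E[Z\log Z]$. By Jensen's inequality, this increment is $\ls\lam_u\log(CV_{2W}(\th_u))$. Its sum over $u$ is $O(\log N)$ by (T1). Hence
\begin{equation}\label{bad}
\sum_j\E_{\xi_{j+1}}\sum_{u\ \rm bad}\lam_u\ls\ell^{2/3}\frac nW\,\eps^{-1}\log N\le n\ell^{-1/5}.
\end{equation}

\smallskip
{\em Step 4: jumps.} With $\xi_{j+1}$ still fixed, define
$$
X(\ell)^2=\sum_{w\in\Wk(j-\ell)}\big\|(H'(\gamma\mu_w)-N^{1/4})_+\big\|^2 .
$$
We compare $X(\ell)$ with $X(\ell/2)$. Split $\mu=\mu^{\rm g}+\mu^{\rm b}$ into good and bad cylinders, and put $h_w=(|D_j(\gamma\mu^{\rm g}_w)|-2\eps\bar Z(\gamma\mu_w))_+$. Then $|h_w-H'(\gamma\mu_w)|\le|D_j(\gamma\mu_w^{\rm b})|$. Moreover, $h_w$ is subadditive under subdivision of $[w]$, and is at most the sum of $H(\mu_u)$ over the good $u$ extending $w$. For $h_i\ge0$ and $b\ge0$ we have
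$$
\Big(\sum h_i-b\Big)_+^2\le\sum(h_i-b)_+^2+2\sum_{i\ne i'}h_ih_{i'},
$$
as one sees by singling out the largest $h_i$. Minkowski's inequality and \eqref{orth} now give
$$
X(\ell)\le X(\ell/2)+C(I_\ell+I'_\ell+N^{-40})^{1/2}.
$$
Here $I_\ell$ is the sum of $\langle H(\mu_u),H(\mu_v)\rangle$ over good $u,v$ with $j-\ell\le d(u\wedge v)<j-\ell/2$. The term $I'_\ell$ is the sum of $\lam_vV_L(\th_v)$ over the $v\in\Wk(j-L)$ lying in bad cylinders.

By \eqref{equi}, with $\eta=\ell^{-4/3}$ and $K\ls16^W$, we have $\sum_jI_\ell\ls\ell^{-1/3}R_Nn$. By \eqref{holder} and \eqref{bad}, $\sum_j\E_{\xi_{j+1}}I'_\ell\ls\ell^{-c}L^2R_Nn$. At the last level, (T2) gives $\sum_jX(\ell_0)^2\ls n/\ell_0$. There are $O(\log N)$ levels, and $\Wk(j-\ell)$ consists of the empty word once $\ell\ge j$. So $X_j=(H'(\gamma\mu)-N^{1/4})_+$ satisfies
$$
\sum_j\E X_j^2\ls\ell_0^{-c}L^3R_Nn\le nT^{-2}
$$
for large $B$. Finally, $|D_j|\le8\eps Z_j+2N^{1/4}+2X_j$, whence
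$\Delta_k^*\le16\eps TZ_k+4TN^{1/4}+4\sum_{k\le j<k+T}X_j$.
This implies \eqref{B2}.
\end{proof}

In the rest of the section, $Y_k=Z_k(\gamma_k\mu)/n$ and $n'=T\lfloor n/T\rfloor$. Stopping times take values in $\{0,T,\dots,n',\infty\}$.

\begin{proof}[Proof of Proposition \ref{dens}{\rm(a)}]
Take $F=p_\th$. By (T3), the weights $\gamma_k=1$ are admissible. Let $\tau$ be the first $k$ with $Y_k\ge y$, and put $b=100\sqrt y/\beta$. Define $\Phi(z)=ze^{b\sqrt z}$ on $[0,y+1]$ and continue it by its tangent line. Then $\Phi$ is convex, $z\le\Phi(z)\le e^{300y/\beta}z$, and $\Phi''(z)\ge\frac14b^2e^{b\sqrt z}$ on $(0,y+1)$. So for $z<y$,
$$
\Phi(z+v)\ge\Phi(z)+\Phi'(z)v+\tfrac1{22}b^2e^{b\sqrt z}\,v^2\,1_{\{|v|\le b^{-2}\}} .
$$
By \eqref{var} and the Block Lemma, on $\{k<\tau\}$,
$$
\E(\Phi(Y_{k+T})|\Fk_k)\ge\Big(1+\frac{\beta b^2T}{22n}\Big)\Phi(Y_k)-e_k,
$$
where $e_k\ge0$ and $\sum_k\E e_k\ls b^2e^{b\sqrt y}n^{-1}\log^{-10}N=o(1/n)$. Since $\E Y_k=1/n$, optional stopping of the discounted process gives
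$$
1\le e^{300y/\beta}\,\E[Z_\tau(\mu);\tau<\infty]+e^{b\sqrt y-\beta b^2/50}+o(1).
$$
The middle term equals $e^{-100y/\beta}$. The conclusion follows from \eqref{bias}, because $\varphi\le1$ and $|s_j-p_\th x|\le2^{-j}$ under $\mathbb P_x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dens}{\rm(b)}]
Constants may depend on $C_0$. On $X$ we have $\sum_kg_k\asymp n$. Let $\chi_k$ be the indicator of the sequences with no irregular prefix of depth less than $k-N^{0.95}$.

\smallskip
{\em Proof of \eqref{frost}.} The weights $\gamma_k=\chi_k\exp(-\frac8n\sum_{k'<k}g_{k'})$ are admissible and are bounded below on $X$. Let $y=3\log\log N$ and $\Phi(z)=e^{\min(z,y+1)}-1$. Let $\tau$ be the first $k$ with $Y_k\ge y$ or $\Delta_{k-T}^*>n$. We have $Y_{k+T}\le Y_k+\Delta_k/n-Q_k$, where
$$
Q_k=n^{-1}Z_{k+T}\big(\gamma_k(1-e^{-8g_k/n})\mu\big)\le8T^2n^{-1}(Y_k+\Delta_k/n).
$$
Also $\E(Q_k|\Fk_k)\ge4n^{-2}Z_k(\gamma_kg_k\mu)$. On $\{k<\tau\}$, the inequality $e^z\le1+z+z^2$ for $z\le1$ yields
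$$
\Phi(Y_{k+T})-\Phi(Y_k)\le e^{Y_k}\Big(\frac{\Delta_k}n-\frac{Q_k}2+\frac{2\Delta_k^2}{n^2}\Big)+Ce^y\Big(\frac{\Delta_k^*}n\Big)^21_{\{\Delta_k^*>n\}} .
$$
By the Block Lemma, $\E\Phi(Y_{\tau\wedge n'})\ls1/n$. Hence $\mathbb P(\tau<\infty,\,Y_\tau\ge y)\ls e^{-y}/n$. Using \eqref{B2} again for the overshoot, we get
$$
\E[Z_\tau(\mu|_X);\tau<\infty]\ls ye^{-y}+y\log^{-10}N\ls\log^{-2}N .
$$
Suppose that $x\in X$ and $\mu(X\cap F^{-1}B(F(x),2^{-j-2}))>Cyn2^{-j}$ for some $j\le n'$, with $C$ large. Then $\tau<\infty$ whenever $|s_j-F(x)|\le2^{-j-1}$, so $\mathbb P_x(\tau<\infty)\ge c$. By \eqref{bias}, these $x$ have measure $\ls\log^{-2}N$. We remove them.

\smallskip
{\em Proof of \eqref{sep}.} Now take $\gamma_k=\chi_k$ and $M=n\log^{-2}N$. Let $\tau$ be the first $k$ with $Z_k(\chi_k\mu)\ge M$. Let $\Phi(z)=z^2$ on $[0,4M]$, continued by its tangent line, so that $\Phi'\le8M$. The decrease of the weights removes mass at most 1 in total. Summing the expected increments of $\Phi$, we get $\sum_k\E[\Delta_k^2;\,k<\tau,\,|\Delta_k|\le3M]\le16M$. The Block Lemma then gives
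$$
\sum_k\E[Z_k(\chi_kg_k\mu);k<\tau]\ls M .
$$
By \eqref{bias}, the $x\in X$ with $\mathbb P_x(\tau=\infty)=1$ have measure $\ls M/n$. Remove them. Every remaining $x$ satisfies $\mu(F^{-1}B(F(x),r))\gtrsim Mr$ for some $r\ge2^{-n}$. By the covering lemma, their images meet $O(2^n/M)$ intervals of the grid $2^{-n}\mathbb Z$.

Call two sequences {\em unrelated} if their common prefix has depth less than $n^{0.9995}$. By \eqref{mass}, (T1) and H\"older's inequality, there is $\eta>0$ such that
$$
2^n\mu^2\{(x,x')\in X^2\text{ unrelated}:\ |F(x)-F(x')|\le2^{1-n}\}\ls n^{1-2\eta}.
$$
Put $b=2^{-n}n^{1-\eta}$. Remove the $x$ whose grid interval has $F(\mu|_X)$-mass less than $b$. Remove also the $x$ for which the unrelated $x'\in X$ with $|F(x)-F(x')|\le2^{1-n}$ have mass at least $b/2$. The total measure lost is $\ls n^{-\eta}\log^2N$.

Suppose that two remaining points $x,x'$ are unrelated and $|F(x)-F(x')|\le2^{-n}$. Every point of $X$ mapped into the grid interval of $x$ is unrelated to $x$ or to $x'$. So this interval has mass less than $b$, a contradiction.
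\end{proof}

\section{Concluding remarks}

The lower bound also applies to the neighborhoods studied in \cite{BLZ}. There Hochman's argument gives the lower bound $c_\eps\delta^\eps$ from every point, for strongly separated homothetic sets.

\begin{corollary}
Let $\Lam$ be as in Theorem \ref{main} and let $a\notin\Lam$. Then there is $c_a>0$ such that, for small $\delta$,
$$
|P_a(\Lam^{(\delta)})|\ge\frac{c_a}{\log(1/\delta)\,\log\log\log(1/\delta)} .
$$
\end{corollary}

\begin{proof}
Since $\Hk^h(P_a\Lam)>0$, at least $c/h(\delta)$ arcs of length $\delta$ are needed to cover $P_a\Lam$. The set $P_a(\Lam^{(\delta)})$ contains a $c\delta$-neighborhood of $P_a\Lam$.
\end{proof}

\noindent{\bf Remark.} When $\G$ is finite, we obtain finite measure on each $\Theta_i$, with bounds that grow with $i$. We do not determine the points $a$ for which the total measure is then finite. Our covers use arcs of different lengths, so they give no upper bound for $|P_a(\Lam^{(\delta)})|$ at a prescribed scale $\delta$.

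\end{document}
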